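\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\bad}{\operatorname{bad}}
\newcommand{\LL}{\mathcal L}

\begin{document}
\title{Random walks and commutator length in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exact asymptotics of commutator length and stable commutator length along random walks in any finitely generated acylindrically hyperbolic group. Suppose the walk is symmetric, has an exponential moment, and has asymptotic entropy $h$. Then its position at time $n$, conditioned to lie in the commutator subgroup, has commutator length $(\frac h4+o(1))\frac n{\log n}$ and stable commutator length $(\frac h6+o(1))\frac n{\log n}$. This applies in particular to mapping class groups. We deduce the conjecture of Calegari--Walker on the stable commutator length of random closed geodesics in closed hyperbolic manifolds.
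\end{abstract}

\section{Introduction}

This paper is about the algebraic complexity of the elements produced by a random walk in a group acting on a hyperbolic space. Such elements behave in many ways like free generators. They generate free, quasi-convex subgroups \cite{MS,TT}, and Abbott--Hull \cite{AH} showed that they form free products with many fixed subgroups. The reason is that a random path of length $n$ has no \emph{matches} of linear length: no long piece of it fellow travels a translate of another piece. At the scale $\log n$, however, matches are abundant. They allow one to glue the path to itself, and so to build surfaces that it bounds. We find out exactly how efficiently this can be done.

The relevant invariants are the \emph{commutator length} $\cl(g)$, the least number of commutators with product $g\in[G,G]$, and the \emph{stable commutator length} $\scl(g)=\lim\cl(g^k)/k$. Calegari--Maher \cite{CM} proved that the stable commutator length of a random element has order $n/\log n$ in hyperbolic groups, mapping class groups, and other groups acting on hyperbolic spaces. Their upper and lower bounds differ by a multiplicative constant. For uniformly random reduced words in a free group of rank $k$, Calegari--Walker \cite{CW} found the exact constant $\frac16\log(2k-1)$, and they conjectured generalizations to hyperbolic groups and manifolds.

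We need some terminology to state our results. Let $G$ be a finitely generated group with word length $|\cdot|$. Call a probability distribution $\mu$ on $G$ \emph{admissible} if it is symmetric, its support generates $G$, and $\sum\mu(g)e^{c|g|}<\infty$ for some $c>0$. The basic example is the uniform measure on a finite symmetric generating set. Let $w(n)=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. The \emph{asymptotic entropy} of $\mu$ is
\[
h=\lim_{n\to\infty}-\frac1n\sum_g\mu^{*n}(g)\log\mu^{*n}(g).
\]
It is positive when $G$ is non-amenable \cite{KV}.

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated acylindrically hyperbolic group, and let $\mu$ be an admissible distribution with asymptotic entropy $h$. Let $\e>0$. For all sufficiently large even $n$, conditioned on $w(n)\in[G,G]$, we have
\[
\left|\cl(w(n))\frac{\log n}{n}-\frac h4\right|\le\e
\qquad\text{and}\qquad
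\left|\scl(w(n))\frac{\log n}{n}-\frac h6\right|\le\e
\]
with probability at least $1-\exp(-n^{1/6})$. If $G$ is perfect, then $\cl(w(n))\frac{\log n}n\to\frac h4$ and $\scl(w(n))\frac{\log n}n\to\frac h6$ almost surely.
\end{thm}

Thus the entropy can be read off from the commutator length of one typical element, and the ratio $\cl/\scl$ tends to $3/2$ whatever the group and the walk. To our knowledge, the statement about $\cl$ is new even for free groups. The upper bounds hold in every finitely generated group. The lower bounds need some negative curvature, since $\scl$ vanishes on $SL_3(\Z)$ although $h>0$.\\

\noindent{\bf Applications to random subgroups.}
The same proof computes $\scl$ on the subgroup generated by several walks. For free groups, this is the ``random rigidity'' phenomenon of \cite{CW}.

\begin{thm}\label{thm:subgroup}
Let $G$ and $\mu$ be as in Theorem \ref{thm:main}, and let $w_1(n),\dots,w_r(n)$ be independent random walks, with $n$ even, each conditioned to lie in $[G,G]$. Let $W\in G*\mathbb F(z_1,\dots,z_r)$ satisfy $W(1,\dots,1)\in[G,G]$, and let $t_i$ be the exponent sum of $z_i$ in $W$. Then
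\[
\scl\big(W(w_1(n),\dots,w_r(n))\big)\frac{\log n}{n}\longrightarrow\frac h6\big(|t_1|+\dots+|t_r|\big)
\]
in probability.
\end{thm}

\noindent{\bf Applications to mapping class groups.}
The mapping class group of a closed surface $\Sigma$ of genus at least $3$ is perfect and acylindrically hyperbolic. Theorem \ref{thm:main} therefore gives the following.

\begin{cor}
Let $w(n)$ be an admissible random walk on the mapping class group of $\Sigma$. Let $g_n$ be the least genus of a compact oriented surface with one boundary component which carries an oriented $\Sigma$--bundle with boundary monodromy $w(n)$. Then $g_n\sim\frac h4\cdot\frac n{\log n}$ almost surely.
\end{cor}

\noindent{\bf Applications to hyperbolic manifolds.}
The next statement involves no random walk. Its assertion about $\scl$ is the conjecture for hyperbolic manifolds in the appendix of \cite{CW}.

\begin{thm}\label{thm:manifold}
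Let $M$ be a closed hyperbolic manifold of dimension $d\ge2$, and let $\delta,\e>0$. Choose $\gamma$ uniformly among the null-homologous closed geodesics with length in $[T-\delta,T+\delta]$. There is $c>0$ such that for all large $T$, with probability at least $1-\exp(-T^c)$,
\[
\left|\cl(\gamma)\frac{\log T}{T}-\frac{d-1}4\right|\le\e
\qquad\text{and}\qquad
\left|\scl(\gamma)\frac{\log T}{T}-\frac{d-1}6\right|\le\e .
\]
\end{thm}

The proof compares counting with a discretization of Brownian motion, and this is why we allow $\mu$ to have infinite support. Finitely supported walks on surface groups have singular hitting measure \cite{Ben,KT}, so they cannot serve this purpose. We do not address the other conjecture in \cite{CW}, about counting in word spheres of hyperbolic groups.\\

\noindent{\bf Methods.}
Both upper bounds come from gluing blocks of about $\log n$ steps in inverse pairs so that almost all vertices are trivalent. For $\scl$ we adapt the tripod construction of \cite{CW}. For $\cl$ only one copy of the word is available, and we use a new greedy procedure.

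For the lower bounds, we use the projections of Bestvina--Bromberg--Fujiwara--Sisto \cite{BBFS} to attach to each element a finite list of \emph{gates}, in the spirit of the separating cosets of Hull--Osin \cite{HO}. Any surface bounded by the element produces \emph{exact} matches between sublists. Each match determines a long increment of the walk from other increments, up to few choices, and so has a cost in entropy. For $\cl$ we compare this cost with the number of ribbon graphs. For $\scl$ we average over combs as in \cite{CW}, and we treat overlaps by sorting according to multiplicity, as in Ollivier's work on random groups \cite{Oll}. Our pivots are a simple version of those in \cite{Gou}.\\

\noindent{\bf Organization.}
Section \ref{sec:prelim} contains background. We prove the upper bounds in Section \ref{sec:upper}. Section \ref{sec:gates} turns surfaces into matches, and Section \ref{sec:lower} contains the lower bounds. The theorems above are deduced in Section \ref{sec:app}.

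\section{Preliminaries}\label{sec:prelim}

The letters $C,c$ denote positive constants, independent of $n$, which may change from line to line. \emph{With high probability} means with probability tending to $1$ as $n\to\infty$.

\subsection{Commutator length}

It is convenient to extend $\cl$ and $\scl$ to all of a finitely generated group $G$. There is $\Lambda\ge1$ such that $\cl(u)\le\Lambda|u|$ for all $u\in[G,G]$. Indeed, fix finitely many words whose exponent vectors form a basis for the relations of $G/[G,G]$. Multiplying a shortest word for $u$ by $O(|u|)$ of these words and their inverses makes all exponent sums zero. Each letter can then be cancelled against an inverse letter at the cost of one commutator. Define
\[
\|g\|=\min\{\cl(gu^{-1})+\Lambda|u| : gu^{-1}\in[G,G]\},\qquad \|g\|_\infty=\lim_{k\to\infty}\|g^k\|/k .
\]
The function $\|\cdot\|$ is symmetric and subadditive, $\|g\|\le\Lambda|g|$, and $\|xgx^{-1}\|\le\|g\|+1$. On $[G,G]$ we have $\|\cdot\|=\cl$ and $\|\cdot\|_\infty=\scl$.

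The element $(xuy)^k$ is the product of $(xy)^k$ and $k$ conjugates of $u$. Also $(xy)^k$ is the product of $x^ky^k$ and at most $k$ commutators. Hence
\begin{gather}
\big|\|xuy\|-\|xy\|\big|\le1+\|u\|,\qquad \big|\|xuy\|_\infty-\|xy\|_\infty\big|\le1+\|u\|,\label{eq:insert}\\
\|xy\|_\infty\le\|x\|_\infty+\|y\|_\infty+1.\label{eq:subadd}
\end{gather}

A \emph{ribbon graph} is a finite graph thickened to an oriented surface. Each edge has two \emph{sides} on the boundary. A \emph{gluing of degree $k$} of a word $x_1\cdots x_N$ in elements of $G$ is a ribbon graph whose sides are labelled by $\Z/N$ as follows. Each label occurs $k$ times, the labels increase by one along the boundary, and the labels $i,j$ on the two sides of any edge satisfy $x_ix_j=1$.

\begin{lem}\label{lem:gluing}
Suppose $x=x_1\cdots x_N\in[G,G]$ has a gluing of degree $k$ with at least $kV$ trivalent vertices. Then $\scl(x)\le\frac12(\frac N2-V)$. If $k=1$, then $\cl(x)\le\frac12(1+\frac N2-V)$.
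\end{lem}

\begin{proof}
The surface has $-\chi\le k(\frac N2-V)$, and it maps to a $K(G,1)$ with boundary wrapping $k$ times around $x$. If some component is a disc, then $x$ has finite order and $\scl(x)=0$. Otherwise apply \cite[Proposition 2.10]{Cal}. When $k=1$ the surface has one boundary component, and its genus bounds $\cl(x)$.
\end{proof}

\subsection{Group actions}

Let $G$ be acylindrically hyperbolic. It has a non-elementary acylindrical action on a hyperbolic Cayley graph $X$ \cite{Osin}. Fix a basepoint $x_0$ and a loxodromic element $f$, and let $E$ be the maximal virtually cyclic subgroup containing $f$. Give the cosets of $E$ the translates of a word metric on $E$.

Nearest-point projections between the translates of $Ex_0$ satisfy the projection axioms; see \cite[Theorem H and its proof]{BBF} and \cite[Section 4.5]{DGO}. By \cite[Theorem 4.1]{BBFS}, a bounded equivariant modification satisfies the strong axioms. This gives the following statement.

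\begin{thm}\label{thm:proj}
There are $\theta>0$ and, for distinct $A,B\in G/E$, non-empty sets $\pi_A(B)\subset A$ with the following properties, where $d_B(A,D)=\diam(\pi_B(A)\cup\pi_B(D))$.
\begin{enumerate}[(P1)]
\item $\diam\pi_A(B)\le\theta$ and $\pi_{gA}(gB)=g\pi_A(B)$.
\item If $d_B(A,D)>\theta$, then $\pi_A(B)=\pi_A(D)$ and $\pi_D(B)=\pi_D(A)$.
\item For all $A,D$, only finitely many $B$ satisfy $d_B(A,D)>\theta$.
\item The set $\pi_A(yE)x_0$ is uniformly close to the nearest-point projection of $yx_0$ to $Ax_0$.
\end{enumerate}
\end{thm}

\subsection{Random walks}

Let $\mu$ be admissible. By the Shannon theorem for random walks \cite{KV},
\begin{equation}\label{eq:smb}
-\tfrac1n\log\mu^{*n}(w(n))\to h\quad\text{almost surely.}
\end{equation}
We also need a quantitative form of one half of this.

\begin{lem}\label{lem:typical}
For every $\e>0$ there is $c>0$ such that, for all large $L$, we have $\mu^{*L}(w(L))\ge2e^{-(h+\e)L}$ with probability at least $1-e^{-cL}$.
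\end{lem}

\begin{proof}
Choose $k$ such that the entropy of $\mu^{*k}$ is less than $(h+\e/2)k$. The variable $-\log\mu^{*L}(w(L))$ is at most a sum of $\lfloor L/k\rfloor$ independent copies of $-\log\mu^{*k}(w(k))$ and one remainder term of the same kind. These terms have an exponential moment. Indeed, $\sum_g\mu^{*k}(g)^{1-t}<\infty$ for small $t>0$, by H\"older's inequality and the exponential moment of $\mu$. Now apply Chernoff's bound.
\end{proof}

\begin{lem}\label{lem:conc}
Fix $r$. Let $F_n$ be a function of $g_1,\dots,g_{rn}$ which changes by at most $C(1+|g_i|+|g_i'|)$ when one step $g_i$ is replaced by $g_i'$. If $F_n\frac{\log n}n\to\alpha$ in probability, then for each $\e>0$ and all large $n$,
\[
\Prob\big(|F_n\tfrac{\log n}n-\alpha|>\e\big)\le\exp(-n^{1/5}).
\]
\end{lem}

\begin{proof}
Outside an event of probability $Cn\exp(-cn^{1/4})$, all steps have length at most $n^{1/4}$. Conditioned on this, the steps remain independent. By McDiarmid's inequality, $F_n$ is then within $\e n/(2\log n)$ of its conditional mean, except with probability $2\exp(-cn^{1/2}/\log^2n)$. Convergence in probability shows that this mean is $(\alpha+o(1))n/\log n$.
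\end{proof}

\section{Gluing a random word to itself}\label{sec:upper}

In this section $G$ is any finitely generated group and $\mu$ is admissible.

\begin{thm}\label{thm:upper}
For every $\e>0$, with high probability
\[
\|w(n)\|\le\Big(\frac h4+\e\Big)\frac n{\log n}\qquad\text{and}\qquad\|w(n)\|_\infty\le\Big(\frac h6+\e\Big)\frac n{\log n}.
\]
\end{thm}

Fix a small $\e>0$. Take $j=3$ for the first bound and $j=2$ for the second, and set
\[
L=\left\lfloor\frac{(1-\e)\log n}{j(h+\e)}\right\rfloor,\qquad N=\lfloor n/L\rfloor .
\]
Group the steps into blocks $x_1,\dots,x_N$ of $L$ steps each. With high probability every block, and the product of the remaining steps, has length at most $C\log n$. By \eqref{eq:insert}, we may therefore discard the remaining steps and any $n^{1-c}$ blocks, at a cost of $o(n/\log n)$.

Attach an independent fair sign to each block. We regard the blocks as \emph{letters} in $G\times\{\pm1\}$, with $(g,\sigma)^{-1}=(g^{-1},-\sigma)$, so that no letter is its own inverse. The letters are independent with a symmetric law $\nu$. Let $\Omega=\{a:\nu(a)\ge e^{-(h+\e)L}\}$. Then $|\Omega|^j\le n^{1-\e}$, and $\nu(\Omega)\ge1-n^{-c}$ by Lemma \ref{lem:typical}.

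The numbers of occurrences of $a$ and of $a^{-1}$ differ by at most $\sqrt{2N\nu(a)}$ in expectation. The sum of these bounds over $\Omega$ is at most $\sqrt{2N|\Omega|}$. So with high probability, deleting at most $n^{1-c}$ letters makes the word \emph{balanced}: all letters lie in $\Omega$, and each occurs as often as its inverse. A balanced word represents an element of $[G,G]$.

In both cases we will find a gluing with $V\ge(1-\e')N/3$ in Lemma \ref{lem:gluing}, for arbitrarily small $\e'$. The lemma then gives the bound $(1+2\e')N/12+1$, and Theorem \ref{thm:upper} follows because
\[
\frac N{12}\sim\frac{j(h+\e)}{12(1-\e)}\cdot\frac n{\log n}.
\]

\begin{proof}[Proof of the bound for $\|w(n)\|$]
A gluing of degree one is a pairing $i\mapsto\bar\imath$ of the positions with $x_{\bar\imath}=x_i^{-1}$. Its vertices are the cycles of the permutation $i\mapsto\overline{i+1}$.

Fix a large integer $K$. Divide the word into $M=\lfloor N/3K\rfloor$ groups of $3K$ consecutive letters, and a bounded remainder. In each group, put a \emph{forward pointer} on the first letter and a \emph{backward pointer} on the last. A \emph{zip} is a pair $(p,q)$ consisting of a forward and a backward pointer, and its \emph{type} is $(x_p,x_{q-1},x_q)$. Initially each group gives one zip.

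We perform $K$ rounds. In each round, couple zips of type $(a,b,c)\in\Omega^3$ with zips of type $(b^{-1},a^{-1},c^{-1})$, as far as possible, using only the letters read so far. Discard the uncoupled zips. For each couple $(p,q),(p',q')$, make the three pairs
\[
\{p,\,q'-1\},\qquad\{p',\,q-1\},\qquad\{q,\,q'\},
\]
and replace the two zips by $(p+1,q'-2)$ and $(p'+1,q-2)$. Each of the three pairs consists of inverse letters.

In each round a forward pointer reads one new letter and a backward pointer reads two, so no letter is read twice. Given the earlier rounds, the types of the current zips are therefore independent with law $\nu^{\otimes3}$. The map $(a,b,c)\mapsto(b^{-1},a^{-1},c^{-1})$ is an involution without fixed points which preserves this law. Hence the expected number of zips discarded in a round is at most
\[
3Mn^{-c}+\sqrt{2M|\Omega|^3}=o(M).
\]

After the first round, every zip $(p,q)$ satisfies $\overline{q+1}=p-1$. If it is then coupled with $(p',q')$, the permutation $i\mapsto\overline{i+1}$ has the cycle
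\[
p-1\;\mapsto\;q'-1\;\mapsto\;q\;\mapsto\;p-1 .
\]
Different zips give different cycles. With high probability we thus obtain $(1-o(1))(K-1)M$ trivalent vertices.

Finally, pair the unused letters in $\Omega$ with their inverses as far as possible, and delete the at most $n^{1-c}$ letters that are left. The vertices above involve only paired letters, so they survive. This gives $V\ge(1-\frac1K-o(1))N/3$.
\end{proof}

\begin{proof}[Proof of the bound for $\|w(n)\|_\infty$]
Fix $\delta>0$. For $a,b\in\Omega$ we have $N\nu(a)\nu(b)\ge n^{\e/2}$. Apply Chernoff's bound, treating even and odd positions separately. With high probability, for all $a,b\in\Omega$, the letter $a$ occurs at most $(1+\delta)N\nu(a)$ times and the subword $ab$ occurs at most $(1+\delta)N\nu(a)\nu(b)$ times.

Now balance the word and renumber its letters. Let $n(a)$ be the number of occurrences of $a$. Call $i$ a \emph{corner of type $(x_i,x_{i+1})$} if these two letters were already adjacent before the deletions. Let $n(a,b)$ be the number of corners of type $(a,b)$, and write
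\[
n(a,b)=(1+\delta)N\nu(a)\nu(b)\rho(a,b),
\]
with $\rho=0$ outside $\Omega^2$. Then $0\le\rho\le1$. There are $(1-o(1))N$ corners, so the $\nu\otimes\nu$--average of $\rho$ is at least $1-\delta-o(1)$.

Let $k$ be a large and highly divisible integer. For each pair of positions $\{i,i'\}$ with $x_{i'}=x_i^{-1}$, take $k/n(x_i)$ edges with sides $i$ and $i'$. Each label then occurs $k$ times. An end of an edge consists of the initial point of one side and the terminal point of the other. Call it an \emph{$(i,l)$--end} if these sides are $i+1$ and $l$, respectively. When $x_{i+1}=x_l^{-1}=a$, there are $k/n(a)$ such ends. A gluing is obtained by choosing, for each $i$, any bijection from the terminal points of sides $i$ to the initial points of sides $i+1$. In particular, an $(i,l)$--end, an $(l,m)$--end and an $(m,i)$--end can be joined to form a trivalent vertex.

For each ordered triple $(i,l,m)$ of corners of types $(c^{-1},a)$, $(a^{-1},b)$, $(b^{-1},c)$, we form $\lfloor k\,\omega(a,b,c)/3\rfloor$ such vertices, where
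\[
\omega(a,b,c)=\frac1{(1+\delta)^2N^2\nu(a)\nu(b)\nu(c)} .
\]
There are enough ends for this. Given $i$ and $l$, the letters $a,b,c$ are determined. Counting the three cyclic rotations of each triple, the number of $(i,l)$--ends required is at most
\[
k\,\omega(a,b,c)\,n(b^{-1},c)\le\frac k{(1+\delta)N\nu(a)}\le\frac k{n(a)} .
\]
Complete the bijections arbitrarily. As $k\to\infty$, the number of vertices we prescribed, divided by $k$, tends to
\[
\frac{(1+\delta)N}3\sum_{a,b,c}\nu(a)\nu(b)\nu(c)\,\rho(c^{-1},a)\rho(a^{-1},b)\rho(b^{-1},c).
\]
Since $\rho_1\rho_2\rho_3\ge\rho_1+\rho_2+\rho_3-2$ on $[0,1]^3$, this is at least $(1-3\delta-o(1))N/3$.
\end{proof}

\section{Gates and matches}\label{sec:gates}

From now on $G$ is finitely generated and acylindrically hyperbolic, and we use the projections of Theorem \ref{thm:proj}.

\begin{defn}
Let $A,D\in G/E$. A \emph{gate from $A$ to $D$} is a triple $(B,\pi_B(A),\pi_B(D))$ with $B\ne A,D$ and $d_B(A,D)>2\theta$. Its second and third entries are its \emph{entrance} and \emph{exit}. Exchanging them gives the \emph{reverse} gate. We write $\LL(A,D)$ for the finite set of gates from $A$ to $D$, and $\LL(x,y)=\LL(xE,yE)$ for $x,y\in G$.
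\end{defn}

We often name a gate by its coset. However, two gates are equal only if their entrances and exits are equal too. The next lemma is essentially contained in \cite{BBFS}; compare \cite[Lemma 3.9]{HO}.

\begin{lem}\label{lem:gates}
The sets $\LL(A,D)$ carry $G$--invariant linear orders, making them lists, with the following properties.
\begin{enumerate}[(a)]
\item $\LL(D,A)$ consists of the reverses of the gates of $\LL(A,D)$, in the opposite order.
\item If $B$ is a gate of $\LL(A,D)$, then $\LL(A,D)$ is the concatenation $\LL(A,B)\cdot B\cdot\LL(B,D)$.
\item Let $Z\in G/E$. The longest common initial segment of $\LL(A,D)$ and $\LL(A,Z)$ is disjoint from the longest common final segment of $\LL(A,D)$ and $\LL(Z,D)$. Together they contain all but at most three gates of $\LL(A,D)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:prefix}
d_B(A,D)>\theta\quad\Longrightarrow\quad\LL(A,B)\subset\LL(A,D).
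\end{equation}
If $B'\in\LL(A,B)$, then $\pi_B(B')=\pi_B(A)$ by (P2). So $B'\ne D$ and $d_B(B',D)>\theta$. By (P2) again, $\pi_{B'}(B)=\pi_{B'}(D)$, which proves \eqref{eq:prefix}.

Let $B,B'$ be distinct gates of $\LL(A,D)$. By the triangle inequality, $d_B(B',D)>\theta$ or $d_B(A,B')>\theta$. By (P2), this gives $B'\in\LL(A,B)$ or $B'\in\LL(B,D)$, respectively. These cannot both hold, since then $\pi_B(A)=\pi_B(B')=\pi_B(D)$. Moreover, (P2) shows that $B'\in\LL(A,B)$ if and only if $B\in\LL(B',D)$. In this case declare $B'<B$. This relation is total and antisymmetric by what we have just shown, and transitive by \eqref{eq:prefix}. It can be described using only $A$, or using only $D$. Parts (a) and (b) follow.

For (c), each gate $B\ne Z$ of $\LL(A,D)$ satisfies $d_B(A,Z)>\theta$ or $d_B(Z,D)>\theta$. In the first case, \eqref{eq:prefix} and (b) show that the gates before $B$ form an initial segment of $\LL(A,Z)$. In the second case, the gates after $B$ form a final segment of $\LL(Z,D)$. So the only gates that can be missed are the last one of the first kind, the next one of the second kind, and $Z$. Finally, a gate $B$ in both segments would satisfy $\pi_B(D)=\pi_B(Z)=\pi_B(A)$, which is impossible.
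\end{proof}

Part (c) implies
\begin{equation}\label{eq:triangle}
|\LL(x,z)|\le|\LL(x,y)|+|\LL(y,z)|+3,\qquad\text{and so}\qquad|\LL(x,y)|\le C|x^{-1}y|.
\end{equation}

\begin{defn}
A \emph{match} is a pair $(I,J)$ of intervals, each in a list of gates, such that some $\gamma\in G$ carries the gates of $I$, in order, to the reverses of the gates of $J$, in the opposite order. We call the resulting bijection between $I$ and $J$ the \emph{mirror map}.
\end{defn}

Thus $|I|=|J|$, and any subinterval of $I$ forms a match with its mirror image. We allow empty matches.

\begin{prop}\label{prop:surface}
Suppose that $\|y_1\cdots y_k\|\le m$, and let $g\ge m+k+2$ be an integer. Write the lists $\LL(1,y_1),\dots,\LL(1,y_k)$ in order around a circle. There is a trivalent ribbon graph with $6g-3$ edges and one boundary component, and there are disjoint arcs of the circle, one for each side and in the cyclic order of the sides, such that:
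\begin{enumerate}[(a)]
\item for each edge, the gates on its two arcs form a match;
\item at most $C(m+k)$ gates lie on no arc.
\end{enumerate}
\end{prop}

\begin{proof}
Write $y_1\cdots y_k=[a_1,b_1]\cdots[a_l,b_l]u$ with $1\le l\le m+1$ and $|u|\le m$. Take a polygon whose sides spell this relation, and label its vertices by the partial products. Cut it by diagonals into $k+4l-1$ triangles. On each side or diagonal, from $x$ to $y$, mark one point for each gate of $\LL(x,y)$, in order.

At each corner of each triangle, the two lists starting there have a longest common initial segment. Join the corresponding points by nested arcs around the corner. By Lemma \ref{lem:gates}(c), all these arcs are disjoint, and at most nine points of each triangle are left unjoined.

Glue the sides labelled $a_i$ and $b_i$ in pairs. By equivariance, the marked points agree. We obtain a surface $S$ of genus $l$ whose boundary consists of $k+1$ segments labelled $y_1,\dots,y_k,u^{-1}$. The arcs fit together into disjoint simple curves. A curve starting at a marked boundary point ends at another such point or at an unjoined point. By \eqref{eq:triangle}, all but $C(m+k)$ of the gates on the $y$--segments are therefore joined in pairs. Call the curves joining them \emph{tracks}.

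The vertex labels extend equivariantly to the universal cover of $S$, and the gate is constant along a lifted track. Suppose a lifted track joins boundary segments from $x$ to $xy_i$ and from $x'$ to $x'y_j$. Then $\gamma=x'^{-1}x$ carries its gate in $\LL(1,y_i)$ to the reverse of its gate in $\LL(1,y_j)$. Note that $\gamma$ depends only on the two lifted segments.

At each of the $k+1$ boundary vertices, take a boundary connected sum with a surface of positive genus, away from the tracks, so that the resulting surface $S'$ has genus $g$. No track cuts off a disc from $S'$. Indeed, such a disc would contain no vertex, so the lifted track would have both ends on one segment. Then one coset would occur twice in a list.

Similarly, a rectangle between two parallel tracks of $S'$ contains no vertex, so the two tracks have the same $\gamma$. By Lemma \ref{lem:gates}(b), the part of a list between two of its gates $B<B'$ is $\LL(B,B')$. Hence $\gamma$ matches the two entire intervals of gates along the boundary of the rectangle.

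For each parallel class of tracks, take the rectangle bounded by its outermost members. These rectangles are disjoint. Add further arcs, avoiding the rectangles and the marked boundary points, to obtain a maximal family of disjoint, non-parallel, essential arcs. There are $6g-3$ classes, and they cut $S'$ into hexagons. The dual ribbon graph is as required, with an empty match for each added arc.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Let $\mu$ be admissible. Extend the walk to a two-sided path $(w(t))_{t\in\Z}$, with $w(0)=1$ and $w(t)=w(t-1)g_t$. Fix $r\ge1$, and put $x_i=w((i-1)n)^{-1}w(in)$ for $1\le i\le r$. These are independent copies of $w(n)$.

\begin{thm}\label{thm:lower}
Let $t_1,\dots,t_r\ge0$ be integers with sum $\tau>0$. For every $\e>0$, with high probability
\[
\|w(n)\|\ge\Big(\frac h4-\e\Big)\frac n{\log n}\qquad\text{and}\qquad\|x_1^{t_1}\cdots x_r^{t_r}\|_\infty\ge\Big(\frac h6-\e\Big)\frac{\tau n}{\log n}.
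\]
\end{thm}

By \eqref{eq:insert}, it suffices to prove this for $n$ divisible by a fixed integer $k$. So we may replace $\mu$ by $\mu^{*k}$, which has entropy $kh$.

\subsection{Regular times}

Given a finite set $Q\subset E$, call a time $t$ a \emph{pivot} if for all $s<t<u$, the coset $w(t)E$ is a gate of $\LL(w(s),w(u))$ whose exit lies in $w(t)Q$.

\begin{lem}\label{lem:pivot}
After replacing $\mu$ by a convolution power, there is $Q$ such that $0$ is a pivot with positive probability.
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{MT}, the sequence $w(u)x_0$ converges almost surely to a point of $\partial X$ with non-atomic law. So the limit is not fixed by $f$. Thus $w(u)\notin E$ for large $u$, and $\pi_E(w(u)E)$ stays bounded by (P4). By the Markov property, there are $y\in G$ and a finite $Q_0\subset E$ such that, with positive probability,
\[
yw(u)\notin E\quad\text{and}\quad\pi_E(yw(u)E)\subset Q_0\qquad\text{for all }u\ge0 .
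\]
This remains true for every convolution power of $\mu$.

Choose $q$ such that $f^qQ_0$ and $f^{-q}Q_0$ are more than $2\theta$ apart. The elements $f^qy$ and $f^{-q}y$ differ by a square, and $\mu^{*2}(1)>0$, so both lie in the support of some $\mu^{*k}$. Replace $\mu$ by this power. The forward and backward paths are independent and have the same law. With positive probability, they start with $f^qy$ and $f^{-q}y$ respectively, and both continue as in the display. Then $0$ is a pivot for $Q=f^qQ_0$.
\end{proof}

By \eqref{eq:triangle} and Kingman's theorem, $|\LL(1,w(T))|/T$ converges almost surely to a constant $\lambda$. Pivots have positive density and give distinct gates, so $\lambda>0$.

Fix $0<\e<\min\{h,\frac12\}$. Call a pivot $t$ \emph{regular} if for all $T\ge1$,
\begin{gather}
\big|\,|\LL(w(t),w(t+T))|+1-\lambda T\,\big|\le\e\lambda T+C_0,\label{eq:reg1}\\
\mu^{*T}\big(w(t)^{-1}w(t+T)\big)\le e^{C_0-(h-\e)T}.\label{eq:reg2}
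\end{gather}
By \eqref{eq:smb}, we may fix $C_0$ so large that $0$ is regular with positive probability. By ergodicity, there are then almost surely infinitely many regular times in both directions.

Let $\LL_i=\LL(w((i-1)n),w(in))$, which is a translate of $\LL(1,x_i)$. Number the gates of $\LL_1,\dots,\LL_r$ consecutively, and call these numbers \emph{positions}. An \emph{interval} of positions will always lie in a single list. A regular time $t\in((i-1)n,in)$ gives a gate of $\LL_i$, whose position $\pos(t)$ we also call regular. By Lemma \ref{lem:gates}(b), $\pos$ is increasing, and the gates between regular times $a<b$ of one list form $\LL(w(a),w(b))$. So \eqref{eq:reg1} gives
\begin{equation}\label{eq:pos}
|\pos(b)-\pos(a)-\lambda(b-a)|\le\e\lambda(b-a)+C_0 .
\end{equation}

Call a position \emph{bad} unless it is regular or lies between consecutive regular times of one list that differ by at most $\sqrt{\log n}$. Let $\bad(I)$ be the number of bad positions in $I$.

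\begin{lem}\label{lem:bad}
With high probability, each $\LL_i$ has $\lambda n+o(n)$ gates, and $o(n)$ positions are bad.
\end{lem}

\begin{proof}
The first claim follows from the definition of $\lambda$ and stationarity. The probability that a given time lies in a gap of length more than $\sqrt{\log n}$ between regular times tends to $0$. So these gaps occupy $o(n)$ time in $[0,rn]$, and they contain $o(n)$ positions by \eqref{eq:pos}. By stationarity, the number of positions of $\LL_i$ before its first regular position, or after its last, is bounded in probability.
\end{proof}

\subsection{The cost of a match}

For $g\in G$, let $\mathcal F(g)$ be the set of products $qp^{-1}p'q'^{-1}$, where $q,q'\in Q$ and $p,p'$ lie in entrances of gates of $\LL(1,g)$. Then $|\mathcal F(g)|\le C|\LL(1,g)|^2$.

Let $(a,b]$ and $(s,t]$ be disjoint non-empty time intervals. We say they form a \emph{link}, with \emph{target} $(a,b]$ and \emph{source} $(s,t]$, if $x=w(a)^{-1}w(b)$ and $g=w(s)^{-1}w(t)$ satisfy
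\[
x\in\mathcal F(g),\qquad|\LL(1,g)|\le(2\lambda+C_0)(t-s),\qquad\mu^{*(b-a)}(x)\le e^{C_0-(h-\e)(b-a)}.
\]
This event depends only on the steps in the two intervals. Given all steps outside the target, it has probability at most $C(t-s)^2e^{-(h-\e)(b-a)}$.

A sequence of pairs (target, source) of intervals, of times or of positions, is \emph{triangular} if each target is disjoint from its own source and from all earlier targets and sources. Consider a fixed triangular sequence of time intervals. Integrating out the last target first and continuing backwards, we obtain
\begin{equation}\label{eq:links}
\Prob(\text{all the pairs are links})\le\prod_jC(t_j-s_j)^2e^{-(h-\e)(b_j-a_j)}.
\end{equation}

Put
\[
D=3\lambda\sqrt{\log n},\qquad\eta=\frac{h-\e}{(1+\e)\lambda},\qquad\omega(I,J)=|I|-\bad(I)-\bad(J)-5D .
\]

\begin{lem}\label{lem:link}
Let $n$ be large, and let $(I,J)$ be a match of disjoint intervals with $\omega(I,J)>0$. Then there are regular times $a<b$ with positions in $I$, and $s<t$ with positions in $J$, such that $(a,b]$ and $(s,t]$ form a link and
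\[
(h-\e)(b-a)\ge\eta\,\omega(I,J).
\]
\end{lem}

\begin{proof}
By \eqref{eq:pos}, a run of consecutive non-regular positions either consists of bad positions or has length at most $D$. Let $s$ and $t$ be the first and last regular times of $J$. At least $|J|-\bad(J)-2D-2$ positions lie strictly between them. Let $a$ and $b$ be the first and last regular times in the mirror image of these positions. Then
\[
\pos(b)-\pos(a)\ge|I|-\bad(I)-\bad(J)-4D-3\ge\omega(I,J)+C_0 .
\]
In particular all four times exist, and \eqref{eq:pos} gives the stated inequality.

The element $\gamma$ of the match carries the exit of the gate at time $a$ to the entrance of a gate of $\LL(w(s),w(t))$. As $a$ is a pivot, $\gamma w(a)=pq^{-1}$ for some $p$ in this entrance and some $q\in Q$. Likewise $\gamma w(b)=p'q'^{-1}$. Therefore
\[
w(a)^{-1}w(b)=qp^{-1}p'q'^{-1}\in\mathcal F\big(w(s)^{-1}w(t)\big).
\]
The other two conditions follow from \eqref{eq:reg1} at time $s$ and \eqref{eq:reg2} at time $a$.
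\end{proof}

Since $\pos$ is increasing, a triangular sequence of matches gives a triangular sequence of links.

\subsection{Commutator length}

\begin{proof}[Proof of the first bound in Theorem \ref{thm:lower}]
Take $r=1$, fix $0<\kappa<h/4$, and choose $\e$ such that $\eta\lambda>4\kappa$. Suppose that $\|w(n)\|\le\kappa n/\log n$ and that the conclusion of Lemma \ref{lem:bad} holds.

Apply Proposition \ref{prop:surface} with $k=1$ and $g=\lceil\kappa n/\log n\rceil+3$. We obtain a ribbon graph with $e=6g-3$ edges. Its matches $(I,J)$ have pairwise disjoint intervals, which cover $\lambda n-o(n)$ positions. In each match let $I$ be the later interval. Since $eD=o(n)$, we have $\sum\omega(I,J)\ge\lambda n/2-o(n)$. Lemma \ref{lem:link} gives at most $e$ links, with all targets and sources disjoint, such that
\begin{equation}\label{eq:total}
(h-\e)\sum(b_j-a_j)\ge\eta\lambda n/2-o(n).
\end{equation}

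We count the possible systems of time intervals. Such a system is determined by three pieces of data:
\begin{itemize}
\item the ribbon graph, rooted at its first side;
\item the set of edges that give links;
\item an increasing sequence of at most $4e$ times in $[0,n]$.
\end{itemize}
The last two can be chosen in $\exp(o(n))$ ways, because $e=O(n/\log n)$. To encode the ribbon graph, walk around a spanning tree. For each of the $2e$ half-edges met, record whether it starts a new tree edge, returns along a tree edge, or lies outside the tree. Then record how the $4g$ half-edges outside the tree are paired. So there are at most
\[
3^{2e}(4g)^{2g}=\exp(2\kappa n+o(n))
\]
rooted ribbon graphs.

Since $\log x\le\log\log n+x/\log n$ and $\sum(t_j-s_j)\le n$, we have $\prod C(t_j-s_j)^2=\exp(o(n))$. By \eqref{eq:links}, the probability that some system satisfying \eqref{eq:total} consists of links is at most
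\[
\exp\big(2\kappa n-\eta\lambda n/2+o(n)\big),
\]
which tends to $0$.
\end{proof}

\subsection{Stable commutator length}

A surface may now cover the word any number of times, so we cannot count all surfaces. Instead we bound the length of each configuration of boundedly many matches. In the next two lemmas, the constant $C_q$ depends on $q$ but not on $n$.

\begin{lem}\label{lem:triangular}
Fix $q$. With high probability the following holds for every $\sigma\ge\log n$ and $p\le q$. If a triangular sequence of at most $q$ matches $(I_j,J_j)$ is contained in the union of $p$ intervals of length at most $\sigma$, then
\[
\eta\sum_j\omega(I_j,J_j)\le p\log n+C_q\log\sigma .
\]
\end{lem}

\begin{proof}
We may assume that $\sigma$ is an integer and omit the matches with $\omega\le0$. Apply Lemma \ref{lem:link} to the others. By \eqref{eq:pos}, the resulting times lie in $p$ time intervals of length at most $C\sigma$, and each source has length at most $C\sigma$. There are at most $(rn+1)^p(Cq\sigma)^{4q}$ such systems of times. If the inequality fails, then by \eqref{eq:links} each relevant system consists of links with probability at most $(C\sigma^2)^qn^{-p}\sigma^{-C_q}$. For large $C_q$, the total is at most $\sigma^{-2}$. Now sum over $\sigma\ge\log n$.
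\end{proof}

We next remove the triangularity assumption.

\begin{lem}\label{lem:local}
Fix $q$. With high probability the following holds. Let $U_1,\dots,U_p$ be intervals, with $p\le q$, and let $m(x)$ be the number of indices $i$ with $x\in U_i$. Let $(I_j,J_j)$ be at most $q$ matches. Suppose that each position $x$ lies in at most $m(x)$ of the intervals $I_j,J_j$, counted with multiplicity. Then
\[
\eta\sum_j|I_j|\le p\log n+C_q\Big(\log\sigma+D+\sum_i\bad(U_i)\Big),\qquad\text{where }\sigma=\log n+\sum_i|U_i| .
\]
\end{lem}

\begin{proof}
Order the positions by decreasing $m$, breaking ties by increasing position, and denote this order by $\prec$. Cut each match wherever a position or its mirror image crosses an endpoint of some $U_i$. Cut it also at the centre of the mirror map, and discard the fixed position if there is one. In each resulting match, the two intervals are disjoint and $m$ is constant on each of them. So one interval comes entirely after the other for $\prec$. Call the later interval the target and the earlier one the source.

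Let $\mathcal T$ be the union of the targets. A position $x$ lies in at most $m(x)$ targets, so
\begin{equation}\label{eq:layers}
\sum_j|I_j|-q\le\sum_{x\in\mathcal T}m(x)=\sum_{l=1}^p|\mathcal T\cap\{m\ge l\}| .
\end{equation}
Partition $\mathcal T$ into boundedly many intervals, each contained in one target, and give each of them its mirror image as a source. Listed in the order $\prec$, these matches form a triangular sequence. Those whose targets lie in $\{m\ge l\}$ also have their sources in $\{m\ge l\}$.

The set $\{m\ge l\}$ is a union of $p_l$ maximal intervals, each of length at most $\sigma$. Within each list, $\sum_lp_l$ counts the upward jumps of $m$, so in total $\sum_lp_l\le p$. Lemma \ref{lem:triangular}, applied with a larger value of $q$, gives
\[
\eta\,|\mathcal T\cap\{m\ge l\}|\le p_l\log n+C_q\Big(\log\sigma+D+\sum_i\bad(U_i)\Big).
\]
Sum over $l$ and use \eqref{eq:layers}.
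\end{proof}

\begin{proof}[Proof of the second bound in Theorem \ref{thm:lower}]
Fix $0<\kappa<h/6$. Choose $\e$ small and an integer $d$ large, so that
\begin{equation}\label{eq:choice}
\frac{\eta\lambda(2d-1)}{12\kappa}>d+1 .
\end{equation}
Assume the conclusions of Lemma \ref{lem:bad} and of Lemma \ref{lem:local} with $q=4d$. Put $v=x_1^{t_1}\cdots x_r^{t_r}$, and suppose that $\|v\|_\infty<\kappa\tau n/\log n$. We will reach a contradiction for large $n$.

For some power of $v$, which is a product of $k$ factors $x_i$, the norm $\|\cdot\|$ is at most $\kappa kn/\log n$. All estimates below are uniform in $k$. Apply Proposition \ref{prop:surface} to this product with $g=\lceil\kappa kn/\log n\rceil+k+2$. The circle carries $(\lambda+o(1))kn$ gates, of which $o(kn)$ are bad or lie on no arc. The ribbon graph has $e=(6\kappa+o(1))kn/\log n$ edges. Hence the average of $|I|$ over its matches $(I,J)$ is
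\begin{equation}\label{eq:average}
\ell=\Big(\frac\lambda{12\kappa}+o(1)\Big)\log n .
\end{equation}

Number the sides cyclically by $\Z/2e$, and let $\bar s$ be the side opposite to $s$. The sides $s$ and $s+1$ meet at a trivalent vertex. The third edge at this vertex has sides $\bar s-1$ and $\overline{s+1}+1$, and we call it the \emph{tooth} after $s$. Each edge is the tooth after exactly two sides.

The \emph{comb} at $s$ consists of the edges of the sides $s+1,\dots,s+d$ and the teeth after $s+1,\dots,s+d-1$. It has $2d-1$ edges, counted with multiplicity. Their sides occupy distinct places in the following $d+1$ arcs of the circle:
\begin{itemize}
\item the arc spanned by the sides $s+1,\dots,s+d$;
\item for $1\le i\le d$, the arc spanned by the sides $\overline{s+i}-1$, $\overline{s+i}$, $\overline{s+i}+1$.
\end{itemize}
Cut these arcs at the $k$ points where one list ends and the next begins. Keep the pieces containing an interval of a non-empty match of the comb. Each piece is a copy of an interval of positions. We obtain intervals $U_1,\dots,U_p$, with $p\le4d$, and Lemma \ref{lem:local} applies to them and the matches of the comb.

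Now average the inequality of that lemma over the $2e$ combs. The average of $\sum|I_j|$ is $(2d-1)\ell$. Each point of the circle lies in at most $4d$ of the arcs above, counted over all combs. Therefore:
\begin{itemize}
\item the average of $p$ is at most $d+1+4dk/2e=d+1+o(1)$;
\item the average of $\sum\bad(U_i)$ is at most $4d\cdot o(kn)/2e=o(\log n)$;
\item the average of $\sigma$ is $O(\log n)$, so the average of $\log\sigma$ is $O(\log\log n)$ by concavity.
\end{itemize}
Since $D=o(\log n)$, we conclude that $\eta(2d-1)\ell\le(d+1+o(1))\log n$. This contradicts \eqref{eq:choice} and \eqref{eq:average}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Random elements and random subgroups}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:subgroup}]
Theorems \ref{thm:upper} and \ref{thm:lower} show that $\|w(n)\|\frac{\log n}n\to\frac h4$ in probability.

Let $W$ be as in Theorem \ref{thm:subgroup}. Since $\mu$ is symmetric, we may invert some of the walks and assume that all $t_i\ge0$. The element $W(x_1,\dots,x_r)$ differs from $x_1^{t_1}\cdots x_r^{t_r}$ by a fixed element and boundedly many commutators. By \eqref{eq:insert}, \eqref{eq:subadd} and the same two theorems,
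\[
\|W(x_1,\dots,x_r)\|_\infty\frac{\log n}n\to\frac h6\sum|t_i|
\]
in probability. This includes the case $W=z_1$.

By \eqref{eq:insert}, Lemma \ref{lem:conc} applies to these quantities. So a deviation by $\e$ has probability at most $\exp(-n^{1/5})$. If $G$ is perfect, the Borel--Cantelli lemma gives almost sure convergence.

Finally, let $n$ be even. With probability at least $\frac12$, the element $w(n/2)$ has length at most $Cn$, so its image in $G/[G,G]$ lies in a fixed set of size at most $n^C$. By symmetry and the Cauchy--Schwarz inequality, $\Prob(w(n)\in[G,G])\ge n^{-C}$. Conditioning on this event for each walk multiplies the probability of a deviation by at most a power of $n$. On $[G,G]$ the two functions are $\cl$ and $\scl$.
\end{proof}

\subsection{Hyperbolic manifolds}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
Write $M=G\backslash\mathbb H^d$, choose a point $o\in\mathbb H^d$ with trivial stabilizer, and put $\rho(g)=d(o,go)$. We use the following known facts.
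\begin{enumerate}[(1)]
\item There is a symmetric Lyons--Sullivan measure $\mu$ with support $G$ whose Green function is, away from the identity, a constant multiple of the Green function of the Laplacian on the orbit \cite{BL}. Hence
\[
\sum_n\mu^{*n}(g)\asymp e^{-(d-1)\rho(g)} .
\]
Since $M$ is compact, $\mu$ has an exponential moment \cite{BP}, so it is admissible.
\item The entropy equals the rate of escape in the Green metric \cite{BHM}. Thus $h=(d-1)\ell$, where $\ell=\lim\rho(w(n))/n>0$.
\item For each $\e'>0$, the probability that $|\rho(w(n))-\ell n|>\e'n$ decays exponentially in $n$ \cite{BMSS}.
\item The number of null-homologous closed geodesics of length at most $T$ is asymptotic to a positive constant times $e^{(d-1)T}/T^{1+b/2}$, where $b$ is the first Betti number of $M$ \cite{PS}.
\end{enumerate}

Let $\mathcal B$ be the set of $g\in[G,G]$ with $|\rho(g)-T|\le\delta+2\diam M$ that violate one of the two inequalities of the theorem. By (1),
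\[
|\mathcal B|\le Ce^{(d-1)T}\sum_n\Prob(w(n)\in\mathcal B).
\]
Fix $\e'$ small compared with $\e$. The terms with $|\ell n-T|>\e'T$ have sum at most $Ce^{-cT}$. This follows from (3), together with Chernoff's bound for the total length of the steps when $n$ is a small fraction of $T$.

For the other terms, (2) gives
\[
\frac{hn}{\log n}=(1+O(\e'))\frac{(d-1)T}{\log T}.
\]
By the unconditioned estimate in the previous proof, each such term is at most $2\exp(-n^{1/5})$. Hence $|\mathcal B|\le\exp((d-1)T-T^{1/6})$ for large $T$.

Every closed geodesic of length in $[T-\delta,T+\delta]$ is represented by an element $g$ with $|\rho(g)-T|\le\delta+2\diam M$. So at most $|\mathcal B|$ of the null-homologous ones violate the conclusion. By (4), their total number is at least $e^{(d-1)T}T^{-C}$. The theorem follows.
\end{proof}

\end{document}
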